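\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bt}{\mathbf{t}}

\title[Multiplicity and Singular Times]{Multiplicity and the Singular Times of Mean Curvature Flow of Curves in Arbitrary Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the mean curvature flow through singularities of closed curves in $\R^N$, where tangent flows with higher multiplicity do occur. For every smooth immersed initial curve, we prove that the set of singular times is countable and has only finitely many accumulation points. We also prove that tangent flows are unique, whatever their multiplicity. The main step shows that a singularity modelled by a double line is isolated in spacetime and causes no sudden loss of length. This proves the finiteness conjecture and the no hair conjecture of Ilmanen and H\"attenschweiler away from finitely many times, and proves both conjectures for curves with entropy less than $3$ or total curvature less than $4\pi$.
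\end{abstract}

\maketitle

\section{Introduction}

A family of closed immersed curves $\gamma_t$ in $\R^N$ moves by mean curvature flow, or curve shortening flow, if
\[\partial_t\gamma=k,\]
where $k=\gamma_{ss}$ is the curvature vector and $s$ is arclength. The curvature may blow up long before the curve disappears. Altschuler-Grayson \cite{AG} continued the flow past such times by approximating it with smooth flows in one more dimension. We call their limit a \emph{weak flow}; see Section \ref{SS:weak}.

For embedded surfaces in $\R^3$, the size of the singular set is governed by Ilmanen's multiplicity one conjecture \cite{Ilm95}. A. Sun \cite{ASun} showed how to perturb away closed singularities with multiplicity, and Bamler-Kleiner \cite{BK} proved the conjecture and derived the optimal dimension bound for the singular set. In higher codimension this route is closed, because already a cusp of a curve has a double line as its tangent flow. One has to bound the singular set in the presence of multiplicity.

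For curves, the expected answer was formulated by Ilmanen in a lecture on joint work with H\"attenschweiler. A \emph{hair} is a doubly traced arc which forms at a singular time and then disappears at once. We say that a weak flow has no hair at time $T$ if its length is continuous at $T$.

\begin{conjecture}[see \cite{Ilm16}]\label{Conj}
A weak flow starting from a smooth closed curve in $\R^N$ has no hairs, and it has finitely many singular points in spacetime.
\end{conjecture}

We prove that both statements can fail only at finitely many times. No genericity is assumed.

\begin{theorem}\label{Thm:Main}
Let $\gamma_0$ be a smooth closed immersed curve in $\R^N$ with total curvature $K$, and consider a weak flow starting from $\gamma_0$. There is a set $\E$ of at most $\frac{K}{2\pi}-1$ times with the following property. If $T\notin\E$ is a singular time, then $T$ is isolated among the singular times, there are finitely many singular points at time $T$, and there is no hair at time $T$.

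In particular, the set of singular times is countable, and it has at most $\frac K{2\pi}-1$ accumulation points.
\end{theorem}

The set $\E$ consists of the times at which some singular point is modelled by a line of multiplicity at least three. It is defined by means of the next theorem. Singular points are understood as points of the parametrized curve, so other strands which happen to pass through the same point of $\R^N$ are disregarded.

\begin{theorem}\label{Thm:Tangent}
At every singular point of a weak flow in $\R^N$ the tangent flow is unique, and the rescaled flows converge to it smoothly, sheet by sheet. It is either a single line with multiplicity $m\geq2$, or a closed planar self-shrinker, possibly multiply covered. The second case occurs only when the whole curve shrinks to a point.
\end{theorem}

The multiplicity $m$ is a Gaussian density, so it is bounded by the entropy of $\gamma_0$ in the sense of Colding-Minicozzi \cite{CM}. Hence $\E$ is empty in the following cases.

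\begin{corollary}\label{Cor}
Conjecture \ref{Conj} holds if $\gamma_0$ has entropy less than $3$, or total curvature less than $4\pi$.
\end{corollary}

We do not prove Conjecture \ref{Conj} in full. Our argument leaves open whether hairs or accumulating singularities can occur at a time in $\E$; see Remark \ref{R:open}.

\subsection*{Curve Shortening Flow and Singularities}
In the plane, the number of self-intersections does not increase, and this controls the flow through singularities; see Angenent \cite{Ang91}. The cusp formed by a collapsing loop was described by Angenent-Vel\'azquez \cite{AV}. The absence of hairs at the first singular time of a planar flow was proved very recently in \cite{NoHair}.

Space curves can pass through themselves, and there is no comparable count. Altschuler \cite{Alt} showed that the regions of highest curvature are asymptotically planar. Weak flows were studied in \cite{AG}, \cite{Deck} and \cite{Hat}, and the approximation of \cite{AG} was used by Perelman \cite{Per} to get around the singularities. The best general bounds that we know are that the singular times have Hausdorff dimension at most $1/2$, and that the singular set is at most one-dimensional; see \cite{Deck}, \cite{Hat}, \cite{Ilm16}.

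\subsection*{Tangent Flows with Multiplicity}
By Huisken's monotonicity formula \cite{Hui} and the classification of Abresch-Langer \cite{AL}, a tangent flow of a curve is a closed shrinker or a union of lines. Uniqueness for closed embedded shrinkers of multiplicity one is due to Schulze \cite{Sch}, and the closed case of Theorem \ref{Thm:Tangent} follows from his method. Uniqueness in the presence of multiplicity is among the questions raised in \cite{ASun}. Choi-Seo-Su-Zhao \cite{CSSZ} proved it for the tangent flow at infinity of ancient embedded planar flows. The closest work for space curves is by Q. Sun \cite{QSun}, who showed that a curve with a one-to-one convex projection cannot develop a double line. The last step in our proof of Theorem \ref{Thm:Tangent} is an analogue of his result for every multiplicity, with a different proof.

\subsection*{Ideas of the Proof}
Linear functions solve the heat equation along the flow, so Sturm's theorem applies to them in every codimension. Together with Crofton's formula, it shows that a point of multiplicity $m$ carries total curvature exactly $(m-1)\pi$, unless the whole curve vanishes there. When $m\geq3$, at least $2\pi$ of it is lost. This bounds the size of $\E$.

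A point of multiplicity two need not cost any total curvature, and this is the main difficulty. Near such a point the curve consists of two sheets joined at a fast moving tip. Let $w$ be the difference of the sheets. The flow is singular whenever the tip runs through a zero of $w$, and a hair is an interval of zeros. So we need a unique continuation theorem for $w$. But $w$ is vector valued, and its domain ends at the tip, where we have no curvature bound.

Only one fact about the tip is needed: it removes the area $\int|w|\,dx$ at a rate close to $\pi$, and it creates almost none. Thus the time which the tip spends in a ball is comparable to the size of $w$ there, and every error caused by the tip is small \emph{relative to $w$}. This gives a three interval inequality, in the spirit of Simon's growth lemmas \cite{Sim}. If $w$ vanishes to finite order, its blow ups are then homogeneous caloric polynomials, and these have no further zeros at the final time.

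To exclude infinite order we use a Carleman estimate of the type introduced by Poon \cite{Poon} and Escauriaza \cite{Esc}, followed by analytic continuation. We find that the remaining area always lies so close to the tip that the tip could never reach the singular point.

\subsection*{Organization of the Paper}\mbox{}

In Section \ref{S:Prelim}, we collect standard facts and define weak flows.

In Section \ref{S:Tangent}, we prove Theorem \ref{Thm:Tangent} and bound the size of $\E$.

In Section \ref{S:Hairpin}, we establish the area law and introduce gap functions.

In Section \ref{S:Order}, we prove unique continuation for gap functions.

In Section \ref{S:Proof}, we prove Theorem \ref{Thm:Main}.

\section{Preliminary}\label{S:Prelim}

\subsection{Smooth Flows}
Let $\Gamma$ be a smooth flow of closed curves in $\R^N$ or in $\R^N\times\R/\eps\Z$, parametrized so that $\partial_t\Gamma=k$. We write $\bt$ for the unit tangent, and $\K(J)=\int_J|k|\,ds$ for the total curvature of an arc $J$. By \cite{Alt},
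\begin{equation}\label{E:evol}
\partial_t\,ds=-|k|^2ds,\qquad \partial_t|k|\leq|k|_{ss}+|k|^3
\end{equation}
in the sense of distributions. So for a cutoff function $\psi\ge0$,
\begin{equation}\label{E:TC}
\frac{d}{dt}\int|k|\psi\,ds\leq\int|k|(\psi_t+\psi_{ss})\,ds.
\end{equation}
In particular, length and total curvature do not increase.

We use two facts from \cite{Mil}. The total curvature of an arc is at least that of any inscribed polygon. For an arc in $\R^N$ we have \emph{Crofton's formula}: $\K(J)$ equals $\pi$ times the average, over unit vectors $e$, of the number of critical points of $\langle\Gamma,e\rangle$ on $J$.

For $e\in\R^N$, the function $f=\langle\Gamma,e\rangle-c$ solves $f_t=f_{ss}$, and $f_s$ also solves a linear parabolic equation. \emph{Sturm's theorem} \cite{Ang88} applies to both functions, on the closed curve or on a region on whose boundary the function does not vanish. It says that, unless the function is identically zero, its number of zeros is finite, does not increase, and drops at every multiple zero. Consequently:
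\begin{enumerate}
\item[(S)] If $f$ has the same number of critical points at two times, all of them nondegenerate, then these points move continuously in between. The values at the maxima decrease strictly, and the values at the minima increase strictly.
\end{enumerate}

\begin{lemma}\label{L:eps}
There are constants $\eta_0,C>0$ with the following property. Suppose the flow is defined on $[t_1-\rho^2,t_1]$ and has length at least $\rho$. Let $J$ be a fixed arc of the parameter circle, or the whole circle.
\begin{enumerate}
\item If $\K(J)\leq\eta_0$ at all these times, then at time $t_1$ we have $|k|\leq C/\rho$ at the points of $J$ with intrinsic distance at least $\rho$ from $\partial J$.
\item Let $B\subset\R^N$ be a ball of radius $2\rho$. If at all these times the part of $J$ over $B$ misses $\partial J$ and has total curvature at most $\eta_0$, then at time $t_1$ we have $|k|\leq C/\rho$ over the concentric ball of radius $\rho$.
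\end{enumerate}
\end{lemma}

\begin{proof}
Otherwise, point picking gives a point where $|k|=Q\gg1/\rho$, with $|k|\leq2Q$ on an intrinsic backward parabolic neighbourhood of size $1/Q$. The derivative estimates give $|k|\geq Q/2$ on an arc of length $c/Q$. This is impossible if $\eta_0<c/2$.
\end{proof}

Where the flow is the graph of a vector valued function $y(x,t)$, it solves
\begin{equation}\label{E:graph}
y_t=\frac{y_{xx}}{1+|y_x|^2}.
\end{equation}
Suppose $|y_x|\leq\eta\leq1$ on $(x_0-\rho,x_0+\rho)\times(t_0-\rho^2,t_0]$. The interior estimates give $\rho^{i-1}|\partial_x^iy|\leq C_i\eta$ for $i\geq1$ on the cylinder of half the size. Moreover $y(\cdot,t_0)$ extends holomorphically to $\{|x-x_0|<c\rho\}$, with $|y_x|\leq C$ there \cite{Fri}. The constants depend only on the dimension.

\subsection{Weak Flows}\label{SS:weak}
Let $\gamma_0\colon\R/\Z\to\R^N$ be a smooth immersion. The \emph{ramp} $\Gamma^\eps=(X^\eps,z^\eps)$ is the flow in $\R^N\times\R/\eps\Z$ starting from $u\mapsto(\gamma_0(u),\eps u)$. It is smooth for all $t\geq0$ and satisfies $z_s>0$; see \cite{AG}.

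By a diagonal argument, every sequence $\eps\to0$ has a subsequence with the following properties. The lengths converge for every $t$ to a nonincreasing function $L(t)$. On each rational time interval, the supremum of $|k|$ either stays bounded or tends to infinity, and in the first case $X^\eps$ converges uniformly. We fix such a subsequence.

Let $T_*=\sup\{t:L(t)>0\}$. A time $t<T_*$ is \emph{regular} if the curvatures of the ramps are uniformly bounded near $t$. Near a regular time the ramps converge smoothly, after reparametrization, to a curve shortening flow $\gamma_t$ in $\R^N$. The family of these curves is the \emph{weak flow}. The remaining times in $(0,T_*]$ are \emph{singular}.

Almost every $t<T_*$ is regular. Indeed, for a ramp of length $L^\eps$, the quantity $E=\int|k|^2ds=-(L^\eps)'$ satisfies $E'\leq C(E^3+E^2/L^\eps)$, and a bound for $E$ on a time interval bounds $|k|$ in its interior. So $t$ is regular whenever $L$ is differentiable at $t$. At regular times $(L^2)'\leq-8\pi^2$, so $T_*<\infty$.

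Inequalities for the weak flow are obtained by applying them to the ramps between two regular times and letting $\eps\to0$. This works for \eqref{E:TC} and for Sturm's theorem. It also works for Huisken's formula. For $\Phi=(4\pi(T-t))^{-1/2}e^{-|X-x_0|^2/4(T-t)}$, a ramp satisfies
\begin{equation}\label{E:Huisken}
\frac d{dt}\int\Phi\,ds=-\int\Big|k+\frac{(X-x_0)^\perp}{2(T-t)}\Big|^2\Phi\,ds+\int\frac{z_s^2\,\Phi}{2(T-t)}\,ds,
\end{equation}
and $\int z_s^2ds\leq\eps$. We also note that $|X-x_0|^2$ is a subsolution, and $|X-x_0|^2+2t$ is a supersolution, of the heat equation on a ramp.

Limits of $\gamma_t$ as $t\uparrow T$ are taken along regular times. We say that the ramps have a property \emph{up to time $T$} if there is $t_0<T$ such that, for each $t_1<T$, the property holds on $[t_0,t_1]$ for all sufficiently small $\eps$.

\section{Tangent Flows with Multiplicity}\label{S:Tangent}

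\subsection{Singular Points}
Fix $T\in(0,T_*]$, and put $r=r(t)=\sqrt{T-t}$. We distinguish the \emph{open case} $L(T-)>0$ from the \emph{closed case} $L(T-)=0$.

In the open case the intrinsic distances $d_t$ decrease to a pseudometric $d_T$ on the parameter circle. We identify points at distance zero, and obtain a circle of length $L(T-)$.

\begin{lemma}\label{L:limit}
In the open case, $\gamma_t$ converges uniformly to a closed curve $\gamma_T$ as $t\uparrow T$. The limit
\[\Theta(p)=\lim_{J\downarrow p}\lim_{t\uparrow T}\K(J)\]
exists, and it vanishes for all but finitely many points $p$. Away from these points the curvatures of the ramps are locally bounded up to time $T$, and $\gamma_T$ is smooth and immersed. At these points $\gamma_T$ has one-sided tangents.
\end{lemma}

\begin{proof}
Apply \eqref{E:TC} to $\psi=\chi(d_t(p,\cdot)/\rho)$, where $\chi$ is a standard cutoff function and $\rho$ is small. Since $|\partial_td_t|\leq\int|k|^2ds$, for $t<t'<T$ we get
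\begin{equation}\label{E:almost}
\int|k|\psi\,ds\Big|_{t'}\leq\int|k|\psi\,ds\Big|_{t}+C_\rho\big(L(t)-L(t')+t'-t\big).
\end{equation}
So these integrals converge as $t\uparrow T$. Let $\rho\to0$. Because the total curvature is bounded, the resulting number is less than $\eta_0$ for all but finitely many $p$. Near all other points, Lemma \ref{L:eps}(1) bounds the curvature up to time $T$, and the curves converge smoothly. Every point is intrinsically close to such a point, so the convergence is uniform. The smooth part of $\gamma_T$ has finite total curvature, which gives the one-sided tangents.
\end{proof}

The points with $\Theta(p)>0$ are the \emph{singular points} at time $T$. If there are none, then the curvature bound persists a little beyond $T$ by \eqref{E:evol}, and $T$ is regular. For a singular point $p$ we put $x_0=\gamma_T(p)$. We let $J$ be a small arc around $p$ which contains no other singular point, and such that $\gamma_T\neq x_0$ on $J\setminus\{p\}$.

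In the closed case the convex hulls of the curves are nested, and they shrink to a point $x_0$. We regard the whole circle as one singular point $p$, let $J$ be the whole circle, and put $\Theta(p)=\lim_{t\uparrow T}\K(J)$.

\subsection{Classification and Uniqueness}
The following theorem contains Theorem \ref{Thm:Tangent}.

\begin{theorem}\label{Thm:structure}
Let $p$ be a singular point at time $T$. One of the following holds.
\begin{enumerate}
\item We are in the closed case, all times slightly less than $T$ are regular, and $(\gamma_t-x_0)/r$ converges smoothly to a closed immersed planar shrinker.
\item The parabolic rescalings of $J$ about $(x_0,T)$ converge, locally smoothly at negative times, to $m\geq2$ copies of a line $\R e_0$.
\end{enumerate}
In case (2), put $\ell=m-1$ in the open case and $\ell=m$ in the closed case. Then $\Theta(p)=\ell\pi$, and if $J$ is small then $\langle X,e_0\rangle$ has exactly $\ell$ critical points on $J$ up to time $T$. In the closed case $m$ is even. In the open case the two branches of $\gamma_T$ at $p$ are tangent to $\R e_0$, and they leave $x_0$ in the same direction if $m$ is even.
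\end{theorem}

\begin{proof}
Assume $x_0=0$. Apply \eqref{E:Huisken} on $J$, with a cutoff near $\partial J$ in the open case. Call a sequence of regular times $t_i\uparrow T$ \emph{good} if
\[\int|k+X^\perp/2|^2e^{-|X|^2/4}ds\to0\]
on the curves $\gamma_{t_i}(J)/r_i$, where $r_i=r(t_i)$. Any sequence of times can be made good by changing $r_i$ by a factor $1+o(1)$.

Along a good sequence the rescaled curves are locally bounded in $W^{2,2}$. Their length in $B_R$ is at most $CR$, because the total curvature is bounded. So a subsequence converges in $C^1_{loc}$ to finitely many complete shrinking curves. The limit is nonempty, since $|X|^2+2t$ is a supersolution. Each shrinking curve is planar, and it is either bounded or a line through the origin \cite{AL}. This part of the argument is standard; see \cite[Section 2]{QSun}.

If a bounded curve occurs, then by the length bound we are in the closed case, and the whole curve converges to a closed immersed shrinker $\Sigma$. The $W^{2,2}$ bound makes the convergence smooth on a definite rescaled time interval. The Gaussian length $F$ is analytic on normal graphs over $\Sigma$, so it satisfies the \L ojasiewicz-Simon inequality $|F-F(\Sigma)|^{1-\theta}\leq C\|\nabla F\|_{L^2}$ near $\Sigma$ \cite{Sim}. Since $F\geq F(\Sigma)$ along the rescaled flow, it follows as in \cite{Sch} that the flow remains a small graph and converges to $\Sigma$. This argument does not use embeddedness, and it gives (1).

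From now on all limits consist of lines. Their number $m$ is the Gaussian density of $J$ at $(0,T)$. Fix a good sequence along which the curves converge.

\vspace{5pt}
{\bf Step 1: Counting zeros.} Let $e$ be a unit vector which is not perpendicular to any of the limit lines. In the open case we also require that it is not perpendicular to the one-sided tangents at $p$. Put $f=\langle X,e\rangle$.

Choose $R$ large depending on $e$, and then $i$ large. At time $t_i$ the arc $J$ has distance more than $2r_i$ from the set $\{f=0,\ |X|=Rr_i\}$. The squared distance from a point decreases at rate at most $2$, so $J$ avoids this set up to time $T$. At time $t_i$, the function $f$ has exactly $m$ zeros on $J\cap\{|X|<Rr_i\}$. By Sturm's theorem it has at most $m$ zeros there at later times.

\vspace{5pt}
{\bf Step 2: Counting critical points.} In the closed case let $J'=J$. In the open case let $J'$ be an arc around $p$, so small that $|\gamma_T|<Rr_i$ on $J'$, and that $f_s\neq0$ on $J'\setminus\{p\}$ at time $T$. We claim that $f$ has at most $\ell$ critical points on $J'$ at late regular times.

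The number of these points is eventually constant. They are then nondegenerate, and they converge to $p$, so their values converge to $0$. By (S), the maxima are positive and the minima are negative. Hence there is a zero between any two consecutive critical points. This proves the claim in the closed case.

In the open case, suppose the last critical point is a maximum. Then $f_s<0$ on the following branch of $\gamma_T$, so $f<0$ at that end of $J'$, and there is one more zero. The same holds for a minimum, and at the other end. So there are more zeros than critical points, which proves the claim.

Steps 1 and 2 apply to almost every $e$. The counts are dominated by the count on the whole curve at a fixed regular time, which is integrable in $e$. Crofton's formula now gives $\Theta(p)\leq\ell\pi$.

\vspace{5pt}
{\bf Step 3: The lines coincide.} At time $t_i$ there are $\ell$ arcs joining consecutive passages of $J$ near the origin. Suppose such an arc leaves along the ray of a unit vector $a$, and returns along the ray of a unit vector $b$. Comparison with the polygon $0,a,b,0$ shows that its total curvature is at least $\pi+\angle(a,b)-o(1)$. By Step 2 we must have $a=b$ for every arc, and $\Theta(p)=\ell\pi$.

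So the $m$ lines are equal to one line $\R e_0$, traversed in alternating directions. In particular $m$ is even in the closed case. In the open case the two remaining pieces of $J$ have arbitrarily small total curvature if $J$ is small. Hence they are tangent to $\R e_0$ in the limit, and the line is determined by $\gamma_T$. In both cases the counts in Steps 1 and 2 are exactly $m$ and $\ell$, for every $e$ not perpendicular to $e_0$.

\vspace{5pt}
{\bf Step 4: Smooth convergence.} Fix $\Lambda>1$, and consider the ramps for $T-\Lambda r_i^2\leq t\leq t_i$. In the open case let $J$ shrink slowly with $i$. By \eqref{E:almost} we have $\K(J)\leq\ell\pi+o(1)$ at all these times.

At time $t_i$ there are $m$ points in $\{|X|^2<2(T-t)\}$, separated by points in $\{|X|>R_ir_i\}$, where $R_i\to\infty$. By the maximum principle, each of these points is joined to every earlier time by a path in its own set. The two sets are disjoint in our time interval. So at each time in it there are $m$ points in $B_{\sqrt{2\Lambda}r_i}$, joined by $\ell$ arcs which leave $B_{R_ir_i}$. Each of these arcs has total curvature at least $\pi-o(1)$, and hence at most $\pi+o(1)$.

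Let $A,A'$ be the ends of such an arc, and $Q$ its farthest point. Let $P,P'$ be the points of the arc nearest to $Q$ on either side with $|P|=|P'|=|Q|/2$. The polygon $A,P,Q,A'$ turns by at least $\pi+\angle(P-A,Q-A)-o(1)$. So $P=Q/2+o(|Q|)$, and the same holds for $P'$. Therefore the part from $P$ to $P'$ already has total curvature $\pi-o(1)$.

It follows that over $B_{R_ir_i/2}$ the arc $J$ consists of $m$ strands of total curvature $o(1)$. By Lemma \ref{L:eps}(2) the rescaled strands converge smoothly to static lines. These lines equal $\R e_0$, because they do so at time $t_i$.

\vspace{5pt}
{\bf Step 5: Uniqueness in the closed case.} Let $\Pi$ be the span of all limit lines. A unit vector $e\in\Pi$ is not perpendicular to all of them. So $\langle\gamma_t,e\rangle$ eventually has exactly $m$ zeros and $m$ critical points, all simple. By compactness, this holds for all such $e$ and all regular $t$ beyond one time $t_0$.

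If $\dim\Pi\geq3$, we can choose $e\in\Pi$ perpendicular to both $\gamma_t$ and $\bt$ at some point, which gives a double zero. So suppose $\dim\Pi=2$. Then the projection of $\gamma_t$ to $\Pi$ is immersed, avoids the origin and has nonvanishing curvature. With a suitable orientation its polar angle increases strictly, by $m\pi$ in total, and its curvature is positive.

Let $b(t)>0$ be the largest of the distances from the origin to the $m$ projected sheets. By Step 4, $b/r\to0$. Choose regular times $t_i\uparrow T$ such that $b(t)/r(t)\leq2b_i/r_i$ for $t\geq t_i$, where $b_i=b(t_i)$. Fix a large $R$, and pass to a subsequence. For $r_i/8\leq r(t)\leq r_i$, the projected sheets are graphs over the interval $|x|\leq Rr_i$ of a line in $\Pi$, with slope $o(1)$.

For each sheet we rotate the coordinates by $\pi$ if necessary, so that $x$ increases along it. Its height $y$ then satisfies $y(0)<0$ and $y_{xx}\geq0$. Put
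\[\beta=\frac{y(Rr_i)+y(-Rr_i)-2y(0)}{Rr_i}\geq\frac12\int_{-r_i}^{r_i}y_{xx}\,dx.\]
Along the sheet the polar angle increases by
\[\pi+\arctan\frac{y(Rr_i)}{Rr_i}+\arctan\frac{y(-Rr_i)}{Rr_i}=\pi+(1+o(1))\Big(\beta+\frac{2y(0)}{Rr_i}\Big).\]
The sum over the sheets is at most $m\pi$. Hence $\beta\leq Cb_i/(Rr_i)$ for every sheet.

It follows that the mean of $y$ over $[-r_i,r_i]$ differs from $y(0)$ by at most $Cb_i/R$. Since $|y_t|\leq y_{xx}$, this mean changes by at most $Cb_i/R$ during our time interval. So $b(t)\geq(1-C/R-o(1))b_i$ throughout the interval. But $b(t)\leq b_i/2$ when $r(t)\leq r_i/4$. This contradiction shows that $\dim\Pi=1$.
\end{proof}

In case (2) we call $m$ the \emph{multiplicity} of $p$, and we call $p$ a \emph{double point} if $m=2$. Let $\E$ be the set of times at which there is a singular point of multiplicity at least $3$.

\begin{proposition}\label{P:count}
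The set $\E$ has at most $\frac K{2\pi}-1$ elements.
\end{proposition}

\begin{proof}
Let $T\in\E$. It suffices to show that the total curvature before $T$ is at least $4\pi$, and that it drops by at least $2\pi$ at $T$ if $T<T_*$. In the closed case $T=T_*$ and $\Theta=m\pi\geq4\pi$.

In the open case let $t_i\uparrow T$ be regular times. For almost every $e$ and large $i$, the Morse function $\langle\gamma_{t_i},e\rangle$ has two consecutive critical points whose values differ by $o(1)$. Its oscillation does not tend to zero, so it has at least four critical points. Crofton's formula gives the first claim.

Let $t'>T$ be regular, and suppose $\langle\gamma_{t'},e\rangle$ is a Morse function. If it had as many critical points as $\langle\gamma_{t_i},e\rangle$ for all large $i$, then by (S) two consecutive ones would have the same value. This is impossible. So the number drops by at least two, and Crofton's formula gives the second claim.
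\end{proof}

\section{Hairpins and Gap Functions}\label{S:Hairpin}

\subsection{The Area Law}
Fix a unit vector $e_0\in\R^N$. We write $x=\langle X,e_0\rangle$, and $y$ for the remaining coordinates. On a ramp these include a continuous lift of $z$.

\begin{definition}
An arc is a \emph{$\delta$-hairpin} if its total curvature is at most $\pi+\delta$, its initial and final tangents make angles at most $\delta$ with $e_0$ and $-e_0$ respectively, and $x$ has exactly one critical point on it.
\end{definition}

A hairpin consists of an outgoing graph $y_+$ and a returning graph $y_-$, which meet at the \emph{tip} $x=D$. We put $w=y_+-y_-$ where both are defined, and $w=0$ for $x\geq D$. For an interval $I$ on which $w$ is defined, $\K(I)$ denotes the total curvature of the part of the hairpin with $x\in I$.

\begin{lemma}\label{L:static}
If $\delta$ is small, a $\delta$-hairpin satisfies, for $x_1<D$ and $x\geq x_1$,
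\begin{align}
\K([x_1,D])&\geq\pi-C\frac{|w(x_1)|}{D-x_1},\label{E:turn}\\
|w(x)|&\leq C\big(|w(x_1)|+\delta(x-x_1)\big).\label{E:thin}
\end{align}
\end{lemma}

\begin{proof}
Let $P_\pm$ be the two points over $x_1$, and let $P$ be a point of the arc between them. The polygon $P_+,P,P_-$ turns by at least $\pi-C|w(x_1)|/|P-P_+|$. Taking $P$ to be the tip gives \eqref{E:turn}. For any $P$, adding the turn from the initial tangent gives
\[\angle(e_0,P-P_+)\leq2\delta+C|w(x_1)|/|P-P_+|.\]
Applying this to both points over $x$ gives \eqref{E:thin}.
\end{proof}

In particular, if $\kappa=|w(x_1)|/(D-x_1)$ is small, then on $\{x\leq x_1\}$ both the total curvature and the slopes are at most $C(\delta+\kappa)$.

The next lemma replaces the formula for the area enclosed by a planar loop.

\begin{lemma}\label{L:area}
For every $\eta>0$ there is $\delta>0$ with the following property. While an arc of a ramp is a $\delta$-hairpin, for every interval $I$ we have
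\begin{equation}\label{E:area}
\int_I|w_t|\,dx\leq\K(I),\qquad\frac d{dt}\int_I|w|\,dx\leq-\K(I)+\eta.
\end{equation}
\end{lemma}

\begin{proof}
Write $\bt=(\bt^x,\bt^y)$. On each graph $y_t=k^y-y_xk^x$. Taking the orientations into account, $w_t\,dx$ is the push-forward under $x$ of the vector valued measure
\[\omega=\bt^xd\bt^y-\bt^yd\bt^x.\]
Since $|\omega|\leq|d\bt|$, the first inequality follows. On a ramp $w\neq0$ for $x<D$. So for the second inequality it suffices to show that $\langle w/|w|,\omega\rangle+|d\bt|$ has total mass $o(1)$ as $\delta\to0$.

The curve $\bt$ has length at most $\pi+\delta$ and almost joins $e_0$ to $-e_0$. When parametrized by its own arclength, it is therefore uniformly within $o(1)$ of a half circle $\cos\theta\,e_0+\sin\theta\,n$, where $0\leq\theta\leq\pi$ and $n\perp e_0$. It follows that $\int\langle\omega,n\rangle=\pi+o(1)$. Hence $\omega-n|d\bt|$ has total variation $o(1)$.

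Fix $\kappa>0$, and let $\theta=\angle(\bt,e_0)$. The points with $\theta\notin[\kappa,\pi-\kappa]$ carry total curvature at most $2\kappa+o(1)$. So it remains to show that $w/|w|=-n+o(1)$ at every other point $P$. By symmetry we may assume that $P$ lies on $y_+$. Let $A$ be the arc over $[x(P),D]$, and $|A|$ its length. Then
\[w(x(P))=-\int_A\bt^yds=-n\int_A\sin\theta\,ds+o(|A|).\]
Between $P$ and the tip we have $\kappa/2\leq\theta\leq\pi/2$. So $\int_A\sin\theta\,ds\geq c_\kappa(D-x(P))$, and
\[|A|\leq\int_A\sin\theta\,ds+2(D-x(P))\leq C_\kappa\int_A\sin\theta\,ds.\]
This proves the lemma.
\end{proof}

Suppose the ramps are $\delta$-hairpins on some time interval. By \eqref{E:area} their functions $w$ are uniformly Lipschitz in time, with values in $L^1$. They converge at regular times, and hence in $L^1$ at all times. We denote the limit by $w$ again. The position $D$ of the tip is nonincreasing. For the weak flow we extend it from the regular times to a right continuous function.

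\subsection{Gap Functions}
We now list the properties of $w$ near a double point. They are all that Section \ref{S:Order} uses.

\begin{definition}\label{D:gap}
An \emph{$\eta$-gap function of size $\rho_0$} is an $L^1$-continuous family of vector valued functions $w(\cdot,t)$ on $[-\rho_0,\infty)$, for $-\rho_0^2\leq t\leq0$, together with nonincreasing functions $D,D^-$ on $[-\rho_0^2,0)$, such that the following hold.
\begin{enumerate}
\item[(G1)] We have $D(t)\geq\sqrt{|t|}/\eta$, and $D(t)\to0$ as $t\uparrow0$. Moreover $w=0$ for $x>D(t)$, and
\[3|t|\leq\int_0^\infty|w(x,t)|\,dx\leq4|t|.\]
\item[(G2)] For every interval $I$ and $t_1<t_2$,
\[\int_I|w(x,t_2)|\,dx\leq\int_I|w(x,t_1)|\,dx+\eta(t_2-t_1).\]
\item[(G3)] On $\{-D^-/2\leq x\leq D-C_*\sqrt{|t|}\}$ we have $w=y_+-y_-$, where $y_\pm$ solve \eqref{E:graph} with slope at most $1$. The slopes are at most $\eta$ where $x\leq D/2$.
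\item[(G4)] The \emph{mass}
\[M(\rho)=\sup_{-\rho^2\leq t\leq0}\int_{-\rho}^\rho|w(x,t)|\,dx\]
satisfies $M(\rho)\leq C_*\rho^2$ for $\rho\leq\rho_0$.
\item[(G5)] Either $D^-\equiv2\rho_0$, or there is a second tip. The latter means that $w$ is defined on $\R$, and that $w(-x,t)$ and $D^-$ also satisfy (G1).
\end{enumerate}
Here $C_*$ is a fixed large constant, and $\eta$ is always small compared with $1/C_*$.
\end{definition}

\begin{proposition}\label{P:gap}
For every $\eta>0$ there are $\delta,\kappa>0$ with the following property. Suppose that an arc of the ramps is a $\delta$-hairpin from time $-a^2$ up to time $0$, with both graphs defined down to $x=-a$. Suppose that at time $0$ the interior of the arc contains a singular point, located at $x=0$. Then $w$ is an $\eta$-gap function of size $\kappa a$.
\end{proposition}

\begin{proof}
By Theorem \ref{Thm:structure} the singular point has $\Theta=\pi$. So the two branches of the limit curve have total curvature at most $\delta$. Hence $D(t)\downarrow0$ and
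\[|w(x,0)|\leq C\delta|x|\quad\text{for }x<0,\qquad w(x,0)=0\quad\text{for }x>0.\]
Now \eqref{E:area} gives (G2), (G4) and the upper bound for the integral in (G1).

Put $\Lambda=\delta^{-1/4}$ and $\kappa=1/(4\Lambda)$. Fix a regular time $t=-r^2$ with $r\leq2\kappa a$. At every time in $[t,0)$, the first part of \eqref{E:area} gives
\[\int_{-\Lambda r}^{-\Lambda r/2}|w|\,dx\leq C(\delta\Lambda^2+1)r^2.\]
Apply \eqref{E:turn} at a point of this interval where $|w|$ is at most its mean. At all these times we get
\begin{equation}\label{E:split}
\K([-\Lambda r,\infty))\geq\pi-C\delta^{1/2},\qquad\K([-2\Lambda r,-\Lambda r])\leq C\delta^{1/2}.
\end{equation}
Using the second of these inequalities in \eqref{E:area}, we find $\int_{-2\Lambda r}^{-\Lambda r}|w(x,t)|\,dx\leq C\delta^{1/2}r^2$. So $|w(x_1,t)|\leq C\delta^{3/4}r$ for some $x_1\in[-2\Lambda r,-\Lambda r]$. By \eqref{E:thin},
\begin{equation}\label{E:width}
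|w(x,t)|\leq C\big(\delta^{3/4}r+\delta\max(x,0)\big)\qquad\text{for }x\geq-\Lambda r.
\end{equation}

On the other hand, the first inequality of \eqref{E:split} and the second of \eqref{E:area} give $\int_{-\Lambda r}^\infty|w(x,t)|\,dx\geq(\pi-o(1))r^2$ as $\delta\to0$. By \eqref{E:width}, the interval $[-\Lambda r,0]$ contributes at most $C\delta^{1/2}r^2$. Hence
\[3r^2\leq\int_0^D|w|\,dx\leq C(\delta^{3/4}rD+\delta D^2).\]
In particular $D\geq c\delta^{-1/2}r$. This proves (G1) at regular times, and by continuity at all times.

Finally let $0<d\leq D(t)$. By (G1), some $x_1\in[D-d,D-d/2]$ has $|w(x_1,t)|\leq C|t|/d$. If $|t|/d^2$ is small, Lemma \ref{L:static} bounds the slopes on $\{x\leq D-d\}$ by $C(\delta+|t|/d^2)$. This bound also holds for the ramps, whether or not $t$ is regular. So the interior estimates give smooth convergence of their sheets on that region. This proves (G3), with $D^-\equiv2\kappa a$.
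\end{proof}

\begin{corollary}\label{C:gap}
Suppose there is a double point at $(0,0)$, with tangent line $\R e_0$. After possibly replacing $e_0$ by $-e_0$, for every $\eta>0$ the difference of the two sheets is an $\eta$-gap function of some size.
\end{corollary}

\begin{proof}
In the open case, Theorem \ref{Thm:structure} and \eqref{E:almost} show that a small arc around the point is a $\delta$-hairpin up to time $0$. So Proposition \ref{P:gap} applies.

In the closed case, Theorem \ref{Thm:structure} shows that the halves $\{x\geq0\}$ and $\{x\leq0\}$ are $\delta$-hairpins up to time $0$, in the directions $e_0$ and $-e_0$. Their tips are at $D$ and $-D^-$, where $D/r$ and $D^-/r$ tend to infinity, and $w(\cdot,0)=0$. So (G1), (G2) and (G4) follow from \eqref{E:area}. Condition (G3) follows as in the last paragraph of the previous proof.
\end{proof}

\section{Unique Continuation for Gap Functions}\label{S:Order}

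On the region in (G3), subtracting the equations \eqref{E:graph} gives a linear system
\begin{equation}\label{E:w}
w_t=\frac{w_{xx}}{1+|\partial_xy_+|^2}+Bw_x,\qquad|B|\leq C|\partial_x^2y_-|.
\end{equation}
We will repeatedly use the following consequence of (G1):
\begin{equation}\label{E:time}
\min(D(t),D^-(t))\leq\rho\leq\rho_0\quad\Longrightarrow\quad3|t|\leq M(\rho).
\end{equation}
In particular $M(\rho)>0$.

\subsection{A Three Interval Inequality}
\begin{lemma}\label{L:compact}
Let $w_i$ be $\eta_i$-gap functions with masses $M_i$, where $\eta_i\to0$. Suppose the ratio of $\rho_i$ to the size of $w_i$ tends to zero, and
\[\limsup_{i\to\infty}\frac{M_i(\lambda\rho_i)}{M_i(\rho_i)}\leq C\lambda^Q\qquad\text{for all }\lambda\geq1.\]
Then a subsequence of $\rho_iw_i(\rho_ix,\rho_i^2t)/M_i(\rho_i)$ converges, locally smoothly on $\R\times(-\infty,0)$, to a polynomial solution $P$ of the heat equation. Its mass satisfies
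\[M_P(\lambda)=\lim_{i\to\infty}\frac{M_i(\lambda\rho_i)}{M_i(\rho_i)}\qquad\text{for all }\lambda>0.\]
In particular $P\neq0$.
\end{lemma}

\begin{proof}
By (G1) and (G3), the rescaled regions on which the slopes are at most $\eta_i$ exhaust $\R\times(-\infty,0)$. There the coefficients of \eqref{E:w} converge smoothly to those of the heat equation. The $L^1$ bounds and the interior estimates give a caloric limit $P$. It has polynomial growth, so it is a polynomial. Clearly $M_P(\lambda)\leq\liminf M_i(\lambda\rho_i)/M_i(\rho_i)$.

For the opposite inequality, let
\[t_i=\inf\{t:\min(D_i(t),D_i^-(t))\leq8\lambda\rho_i\}.\]
By (G1), $t_i=o(\rho_i^2)$. Before time $t_i$ the interior estimates apply on $\{|x|\leq2\lambda\rho_i\}$. So the rescaled functions are equicontinuous, and converge uniformly to $P$, on $[-\lambda,\lambda]\times[-\lambda^2,t_i/\rho_i^2]$.

After time $t_i$, by (G2) and \eqref{E:time}, the integral of $|w_i|$ over $[-\lambda\rho_i,\lambda\rho_i]$ can increase by at most
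\[\eta_i|t_i|\leq\eta_iM_i(8\lambda\rho_i)=o(M_i(\rho_i)).\qedhere\]
\end{proof}

\begin{proposition}\label{P:three}
Suppose $q>0$ is not an integer. There are $\eta_q,C_q>0$ such that every $\eta_q$-gap function of size $\rho_0$ satisfies
\[\frac{M(\rho)}{\rho^{q+1}}\leq C_q\max\Big\{\frac{M(\rho')}{\rho'^{\,q+1}},\frac{M(\rho'')}{\rho''^{\,q+1}}\Big\}\qquad\text{for }0<\rho'\leq\rho\leq\rho''\leq\rho_0.\]
\end{proposition}

\begin{proof}
Otherwise there are counterexamples with $\eta_i\to0$ and constants tending to infinity. Let $\rho_i$ maximize $M_i(\rho)/\rho^{q+1}$ on $[\rho_i',\rho_i'']$. Since $M_i$ is nondecreasing, $\rho_i''/\rho_i\to\infty$. So Lemma \ref{L:compact} gives a nonzero caloric polynomial $P$. We may assume that $\rho_i'/\rho_i\to\lambda_0$.

If $\lambda_0>0$, then $M_P(\lambda_0/2)=0$, which is impossible. If $\lambda_0=0$, then $M_P(\lambda)\leq\lambda^{q+1}$ for all $\lambda>0$. So every term of $P$ has parabolic degree exactly $q$, which is impossible too.
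\end{proof}

Take $q=1/2$, let $\rho'\to0$, and use (G4). We see that every $\eta_{1/2}$-gap function satisfies
\begin{equation}\label{E:decay}
M(\lambda\rho)\leq C\lambda^{3/2}M(\rho)\qquad\text{for }0<\lambda\leq1,\quad\rho\leq\rho_0.
\end{equation}

\subsection{The Vanishing Order}
For the rest of this section, $w$ is the gap function of a double point, as in Corollary \ref{C:gap}. Its \emph{order} is
\[d=\liminf_{\rho\to0}\frac{\log M(\rho)}{\log\rho}-1.\]
By (G4), $d\geq1$.

\begin{theorem}\label{Thm:finite}
The order is finite.
\end{theorem}

\begin{proof}
Suppose $M(\rho)=O(\rho^q)$ for every $q$. Fix a small $\sigma>0$, to be determined. By \eqref{E:time}, for $t$ close to $0$,
\begin{equation}\label{E:far}
\min(D(t),D^-(t))\geq|t|^{\sigma/2}.
\end{equation}

\vspace{5pt}
{\bf Step 1: $w$ is exponentially small near $x=0$.} We claim that for $t$ close to $0$,
\begin{equation}\label{E:small}
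|w(x,t)|\leq\exp(-c|t|^{3\sigma-1})\qquad\text{for }|x|\leq|t|^{2\sigma}.
\end{equation}

By \eqref{E:far} and the interior estimates, $|\partial_x^iy_\pm|\leq C|t|^{-(i-1)\sigma}$ for $i=1,2,3$ on $\{|x|\leq2|t|^\sigma\}$. On the same set $|w|\leq C_q(|x|+\sqrt{|t|})^q$ for every $q$. Let $s$ be the arclength along $y_+$, measured from $x=0$. In the variables $(s,t)$, equation \eqref{E:w} gives
\[|w_t-w_{ss}|\leq C|t|^{-\sigma}|w_s|\qquad\text{for }|s|\leq|t|^\sigma.\]

Put $\tau=-\log|t|$ and $\xi=s/\sqrt{|t|}$. For large $\tau_0$ let
\[v=\chi(s/|t|^\sigma)\,\zeta(\tau-\tau_0)\,w.\]
Here $\chi=1$ on $[-\frac12,\frac12]$ and is supported in $[-1,1]$, while $\zeta=0$ on $(-\infty,0]$ and $\zeta=1$ on $[1,\infty)$. The function $f=v_\tau-v_{\xi\xi}+\frac\xi2v_\xi$ is supported in $\{\tau\geq\tau_0\}$, and
\begin{equation}\label{E:f}
|f|\leq Ce^{-(\frac12-\sigma)\tau}|v_\xi|+C\,\mathbf 1_{\{\tau\leq\tau_0+1\}}+C\,\mathbf 1_{\{|\xi|\geq\frac12e^{(1/2-\sigma)\tau}\}}.
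\end{equation}

Let $\|\cdot\|$ be the norm of $L^2(e^{-\xi^2/4}d\xi\,d\tau)$. Since $w$ vanishes to infinite order, $e^{\lambda\tau}v$ and its derivatives have finite norm for every $\lambda$. Expand $e^{\lambda\tau}v$ in Hermite polynomials in $\xi$, and take the Fourier transform in $\tau$. The map from $e^{\lambda\tau}v$ to $e^{\lambda\tau}f$ multiplies the $j$-th coefficient by $i\omega+\frac j2-\lambda$. If $\lambda\geq1$ and $\lambda\in\frac14+\frac12\Z$, then $|\frac j2-\lambda|\geq\frac14$ and $j\leq C\lambda(\frac j2-\lambda)^2$. Therefore
\begin{equation}\label{E:Carleman}
\|e^{\lambda\tau}v\|+\lambda^{-1/2}\|e^{\lambda\tau}v_\xi\|\leq C\|e^{\lambda\tau}f\|.
\end{equation}

Choose such a $\lambda$ within distance $1$ of $e^{(1-3\sigma)\tau_0}$. Then $\lambda^{1/2}e^{-(\frac12-\sigma)\tau_0}\to0$ as $\tau_0\to\infty$, so the first term in \eqref{E:f} is absorbed on the left of \eqref{E:Carleman}. At time $\tau$, the third term has Gaussian norm at most $C\exp(-ce^{(1-2\sigma)\tau})$. So the last two terms contribute at most $Ce^{\lambda(\tau_0+1)}$, and we obtain
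\[\int_{\tau_0+2}^{\tau_0+4}\int|v|^2e^{-\xi^2/4}\,d\xi\,d\tau\leq Ce^{-2\lambda}.\]
On $\{|\xi|\leq\sqrt\lambda\}$ we have $v=w$, and the weight is at least $e^{-\lambda/4}$. The interior estimates give $|w|\leq e^{-\lambda/2}$ for $\tau=\tau_0+3$ and $|\xi|\leq\frac12\sqrt\lambda$. Since $\tau_0$ is arbitrary, this proves \eqref{E:small}.

\vspace{5pt}
{\bf Step 2: $w$ is small almost up to the tip.} Let $0\leq x\leq D(t)-|t|^\sigma$, and put $h=D(t)-x$. Since $D$ and $D^-$ are nonincreasing, (G3) holds on a backward cylinder about $(x,t)$ whose size is a fixed multiple of $\min(h,x+|t|^\sigma)$. So $w(\cdot,t)$ extends holomorphically to the disc of radius $c\min(h,x+|t|^\sigma)$ about $x$. The extension is bounded by $1$ for $t$ close to $0$.

The interval in \eqref{E:small} can be joined to any such $x$ by a chain of at most $C\sigma\log(1/|t|)$ of these discs, with consecutive radii comparable. Apply the two constants theorem on the first disc, and the three circles theorem along the chain. Each step raises the bound to a fixed positive power. Hence there is a constant $C_0$, independent of $\sigma$, such that
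\[|w(x,t)|\leq\exp(-c|t|^{C_0\sigma-1})\qquad\text{for }0\leq x\leq D(t)-|t|^\sigma.\]
Now fix $\sigma<1/(2C_0)$. The right hand side is then $o(|t|)$.

\vspace{5pt}
{\bf Step 3: The tip is too slow.} Suppose $D(t/2)\leq D(t)-|t|^\sigma$. By (G1), (G2) and Step 2,
\[\frac32|t|\leq\int_0^{D(t)-|t|^\sigma}|w(x,t/2)|\,dx\leq o(|t|)+\frac\eta2|t|,\]
which is false for $t$ close to $0$. So $D(t)\leq D(t/2)+|t|^\sigma$. Since $D\to0$, summing gives $D(t)\leq C|t|^\sigma$. This contradicts \eqref{E:far}.
\end{proof}

\begin{corollary}\label{C:homog}
The order $d$ is a positive integer, and $M(2\rho)\leq CM(\rho)$ for small $\rho$. For every sequence $\rho_i\to0$, a subsequence of $\rho_iw(\rho_ix,\rho_i^2t)/M(\rho_i)$ converges locally smoothly on $\R\times(-\infty,0)$ to a polynomial $P$ with
\[P(x,0)=x^d\,\mathbf v,\qquad\mathbf v\neq0.\]
In the open case, $w(x,0)\neq0$ for all small $x<0$.
\end{corollary}

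\begin{proof}
Let $q>0$ be a noninteger. If $q>d$, then $M(\rho)/\rho^{q+1}$ is unbounded as $\rho\to0$. Apply Proposition \ref{P:three} with $\rho''$ fixed. For small $\rho'$ the maximum must be its first entry. So $M(\lambda\rho)\leq C\lambda^{q+1}M(\rho)$ for small $\rho$ and $1\leq\lambda\leq\rho''/\rho$.

If $q<d$, then $M(\rho')/\rho'^{\,q+1}\to0$. Letting $\rho'\to0$ in Proposition \ref{P:three} gives the same inequality for $\lambda\leq1$.

By Lemma \ref{L:compact} we obtain a nonzero caloric polynomial $P$, all of whose terms have parabolic degree $d$. Such a polynomial is determined by $P(x,0)=x^d\mathbf v$, so $\mathbf v\neq0$.

In the open case (G3) covers $\{x<0\}$ up to time $0$. So the convergence is uniform near $(-1,0)$, which gives the last statement.
\end{proof}

\section{Proof of Main Theorem \ref{Thm:Main}}\label{S:Proof}

We first show that the hairpins survive the singular time. The last statement of Corollary \ref{C:homog} is what keeps their tips from running away.

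\begin{lemma}\label{L:forward}
Suppose $L(T-)>0$, and all singular points at time $T$ are double points. Let $\delta>0$ be small. For every sufficiently small $\rho>0$ there is $\sigma>0$ such that the following hold for the ramps, when $|t-T|\leq\sigma$ and $\eps$ is small.
\begin{enumerate}
\item The curvature is uniformly bounded on the set $G$ of points with $d_T$-distance at least $3\rho$ from all singular points.
\item For each singular point $p$, the arc $J_p=\{d_T(\cdot,p)\leq5\rho\}$ is a $\delta$-hairpin. In the coordinates centered at $p$, its tip satisfies $D>-\rho$.
\end{enumerate}
In particular, $L$ is continuous at $T$.
\end{lemma}

\begin{proof}
Take $\rho$ so small that the arcs $\{d_T(\cdot,p)\leq7\rho\}$ are disjoint, and that the smooth part of $\gamma_T$ has total curvature less than $\delta/10$ on each of them. By Lemma \ref{L:limit} and Theorem \ref{Thm:structure}, both statements hold up to time $T$.

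Let $C_1$ be a large constant, depending on $\rho$ and on the bounds before time $T$. Start at a regular time in $(T-\sigma,T)$, and follow a ramp as long as $|k|\leq2C_1$ on $G$ and $t\leq T+\sigma$. We show that the curvature bound improves if $\sigma$ is small.

During this time, the points of $G$ move very little, and so do the tangents near $\partial J_p$. Apply \eqref{E:TC} with a fixed cutoff function which equals $1$ on $J_p$ and is supported in $\{d_T(\cdot,p)\leq6\rho\}$. This gives $\K(J_p)\leq\pi+\delta$. By Sturm's theorem, $x$ keeps exactly one critical point on $J_p$. So $J_p$ remains a $\delta$-hairpin.

By Corollary \ref{C:homog}, $\int_{-\rho}^0|w(x,T)|\,dx>0$. By \eqref{E:area}, $w$ changes by at most $C\sigma$ in $L^1$. Hence $D>-\rho$ if $\sigma$ is small. For the same reason, $|w(x_1)|\leq C\delta\rho$ at some $x_1\in[-2\rho,-\frac32\rho]$. By Lemma \ref{L:static}, the slopes on $\{x\leq-2\rho\}$ are at most $C\delta$.

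The points of $\partial G$ lie near $x=-3\rho$. So the interior estimates bound $|k|$ on $\partial G$ independently of $C_1$ and $\sigma$. We choose $C_1$ larger than this bound, and larger than the bound on $G$ before time $T$. Then \eqref{E:evol} and the maximum principle give $|k|\leq\frac32C_1$ on $G$, if $\sigma$ is small. This proves (1) and (2).

By (1), the length of $G$ is continuous at $T$. Letting $\rho\to0$ gives $L(T+)=L(T-)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
Proposition \ref{P:count} bounds the size of $\E$. Let $T\notin\E$ be a singular time, and translate it to $0$. By Lemma \ref{L:limit} there are finitely many singular points at this time. The length is continuous at $0$: this is Lemma \ref{L:forward} in the open case, and it is trivial in the closed case.

It remains to show that $0$ is isolated. In case (1) of Theorem \ref{Thm:structure} this is part of the statement. So we may assume that all singular points at time $0$ are double points.

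Suppose that singular times $t_i\neq0$ converge to $0$. Then $L(t_i-)>0$, and we choose a singular point at each time $t_i$. Let $\delta$ and $\kappa$ be the constants of Proposition \ref{P:gap} for $\eta=\eta_{1/2}$. After passing to a subsequence, these points lie on a $\delta$-hairpin belonging to a single double point $p$ at time $0$. In the open case this is the arc $J_p$ of Lemma \ref{L:forward}. In the closed case we may take it to be the half $\{x\geq0\}$.

Let $w$ be the gap function of $p$, with mass $M$. Let $x_i$ be the $x$-coordinate of the singular point at time $t_i$. It is the position of the tip just before $t_i$, so $x_i\to0$. Put $\rho_i=|x_i|$. We claim that
\begin{equation}\label{E:claim}
\rho_i>0,\qquad t_i=o(\rho_i^2),\qquad t_i\leq M(\rho_i).
\end{equation}

If $t_i<0$, then $x_i\geq D(t_i)$, and \eqref{E:claim} follows from (G1) and Corollary \ref{C:gap}.

If $t_i>0$, we are in the open case and $x_i\leq0$. Proposition \ref{P:gap} applies at $(x_i,t_i)$, with a size independent of $i$. So (G1) at that point gives
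\[3t_i\leq\int_{x_i}^0|w(x,0)|\,dx.\]
The right hand side is at most $M(\rho_i)$. It is also $o(\rho_i^2)$, because the two branches at $p$ are tangent. This proves \eqref{E:claim}.

By Proposition \ref{P:gap}, the translate $w(x_i+\cdot,t_i+\cdot)$ is an $\eta_{1/2}$-gap function of size $\kappa\rho_i$. Let $M_i$ be its mass. By \eqref{E:claim}, \eqref{E:area} and Corollary \ref{C:homog},
\[M_i(\kappa\rho_i)\leq M(2\rho_i)+\max(t_i,0)\leq CM(\rho_i).\]
So \eqref{E:decay} gives
\begin{equation}\label{E:final}
M_i(\lambda\rho_i)\leq C\lambda^{3/2}M(\rho_i)\qquad\text{for }0<\lambda\leq\kappa,
\end{equation}
with $C$ independent of $i$ and $\lambda$.

Now let $P$ be a limit at the scales $\rho_i$, as in Corollary \ref{C:homog}. We may assume that $x_i/\rho_i$ is equal to a fixed $\xi_0\in\{1,-1\}$. Evaluate the left hand side of \eqref{E:final} at time $t_i-\lambda^2\rho_i^2$, and let $i\to\infty$. We obtain
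\[\int_{-\lambda}^\lambda|P(\xi_0+x,-\lambda^2)|\,dx\leq C\lambda^{3/2}.\]
Dividing by $\lambda$ and letting $\lambda\to0$ gives $P(\xi_0,0)=0$. This contradicts $P(\xi_0,0)=\pm\mathbf v\neq0$.

So singular times accumulate only at times in $\E$, and therefore they form a countable set. If $\E$ is empty, they form a compact discrete set, which is finite. This also proves Corollary \ref{Cor}.
\end{proof}

\begin{remark}\label{R:open}
At a point of multiplicity at least three, a sheet can end in a tip on each side. The difference of two adjacent sheets is then forced by a tip which belongs to another pair of sheets. The time spent by that tip in a ball is measured by the gap of the other pair, which may be much larger. So the analogue of \eqref{E:time} fails. This is why our proof gives no information about hairs or accumulation at the times in $\E$.
\end{remark}

\end{document}
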